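\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,amsthm,enumitem}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\Csp}{\mathscr{C}}
\newcommand{\good}{\mathscr{G}}
\newcommand{\cost}{\mathcal{K}}
\newcommand{\ev}{\mathcal{E}}
\newcommand{\Ikpz}{I_{\mathrm{KPZ}}}
\newcommand{\Ipr}{I_{\mathrm{prof}}}
\newcommand{\me}{\mathsf{e}}
\newcommand{\md}{\mathsf{d}}
\newcommand{\p}{\mathsf{p}}
\newcommand{\f}{\mathsf{f}}
\newcommand{\g}{\mathsf{g}}
\newcommand{\h}{\mathsf{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ch}[1]{\langle #1\rangle}
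\newcommand{\norm}[1]{\Vert #1\Vert}
\renewcommand{\d}{\,\mathrm{d}}

\title[The KPZ equation in all upper-tail regimes]{Large deviations and spacetime limit shapes of the KPZ equation in all upper-tail regimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a process-level, upper-tail large deviation principle for the KPZ equation, jointly in the starting and ending points in spacetime. It holds whenever the deviation is much larger than both one and the typical fluctuation, in short, unit-order, or long time. We deduce the $n$-point large deviation principle and the spacetime limit shape for every upper-tail configuration, concave or not, with an explicit rate of concentration. We also deduce symmetry breaking under the two-delta initial condition. These results settle two conjectures of Lin and Tsai. The explicit rate comes from a stability inequality for the underlying variational problem, which we prove with a system of annihilating particles.
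\end{abstract}
\maketitle

\section{Introduction}
Our subject is the upper tail of the Kardar--Parisi--Zhang (KPZ) equation \cite{KPZ86}
\begin{equation}\label{e.kpz}
\partial_t h=\tfrac12\partial_{xx}h+\tfrac12(\partial_xh)^2+\eta,\qquad (t,x)\in(0,\infty)\times\R,
\end{equation}
driven by spacetime white noise $\eta$. For the narrow wedge solution $h_{\mathrm{nw}}$, Lin and Tsai \cite{LT23} obtained an $n$-point Large Deviation Principle (LDP) and the associated spacetime limit shape. Their theorem requires the configuration to be concave and the deviation to be much larger than the time scale. We remove both requirements, make the concentration quantitative, and derive the result from an LDP for the whole spacetime field.

Take a sequence of pairs $(N,T)$ of positive numbers such that
\begin{equation}\label{e.scaling}
\beta:=N^2T\to\infty,\qquad v:=N^3T\to\infty.
\end{equation}
We index by $N$ and write $\lim_N$ for limits along the sequence, although $N$ may stay bounded or tend to zero. Set
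\begin{equation}\label{e.hN}
h_N(t,x):=\tfrac1\beta\big(h_{\mathrm{nw}}(Tt,NTx)+\log\sqrt{2\pi Tt}+\tfrac{Tt}{24}\big).
\end{equation}
Given $x_1<\dots<x_n$, let
\[
\ev_{N,\delta}(\vec r):=\{|h_N(1,x_i)-r_i|\le\delta\text{ for all }i\},\qquad
\mathscr R:=\{\vec r\in\R^n:r_i\ge-x_i^2/2\text{ for all }i\}.
\]
The rate function $\Ikpz$, the limit shape $\h_\star$, and the length $L$ below are defined in Section~\ref{s.rate}.

\begin{thm}\label{t.main}
Assume \eqref{e.scaling}. For every $\vec r\in\mathscr R$ and $R,\eps\in(0,\infty)$,
\begin{gather}
\label{e.main1}
\lim_{\delta\to0}\limsup_N\Big|\frac1v\log\PP[\ev_{N,\delta}(\vec r)]+\Ikpz(\vec r)\Big|=0,\\
\label{e.main2}
\limsup_{\delta\to0}\limsup_N\frac1v\log\PP\Big[\sup_{(0,1]\times[-R,R]}|h_N-\h_\star|\ge\eps\ \Big|\ \ev_{N,\delta}(\vec r)\Big]
\le-\min\Big\{\frac{\eps^2}{16L},\frac{\eps^{3/2}}8\Big\}.
\end{gather}
\end{thm}

Theorem~1.1 of \cite{LT23} covers the case where $N\to\infty$, $\vec r$ lies in the interior of the set of concave configurations, and $t\ge1/R$. It has an unspecified negative constant in \eqref{e.main2}. Conjecture~1.2 of that paper asks for all $\vec r\in\mathscr R$ and $N\ge1$, and is contained in Theorem~\ref{t.main} once the height is centered as in \eqref{e.hN}.

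\subsection{Scaling regimes, SHE, the spacetime field}
The function \eqref{e.hN} exceeds the one used in \cite{LT23} by $\beta^{-1}\log\sqrt{2\pi t}+t/(24N^2)$. This difference is negligible on $[1/R,1]$ when $N\to\infty$. When $N$ is bounded, the second term is already needed for the law of large numbers \cite{ACQ11}.

The deviations under study have size $\beta=v^{2/3}T^{1/3}$, so \eqref{e.scaling} says that they are much larger than $1+T^{1/3}$. This includes the hyperbolic regime $N=1$ and the moderate deviations $T^{-1/3}\ll N\ll1$. At the two boundaries of \eqref{e.scaling} the behavior changes. For $\beta=1$ and $T\to0$, one enters the weak-noise regime, where the rate function is different \cite{LT21}. For $v=1$ and $T\to\infty$, one sees typical fluctuations.

We interpret \eqref{e.kpz} in the Hopf--Cole sense. Let $Z(s,x;t,y)$ be the fundamental solution of the Stochastic Heat Equation (SHE) $\partial_tZ=\frac12\partial_{yy}Z+\eta Z$, so that $h_{\mathrm{nw}}=\log Z(0,0;\cdot,\cdot)$. Let $W(s,x;t,y)$ be the ratio of $Z(s,x;t,y)$ to the heat kernel. On $\D:=\{(s,x;t,y):0\le s\le t\le1,\ x,y\in\R\}$, define
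\begin{equation}\label{e.wN}
w_N(s,x;t,y):=\tfrac1\beta\big(\log W(Ts,NTx;Tt,NTy)+\tfrac{T(t-s)}{24}\big).
\end{equation}
For $s<t$, put $\md(s,x;t,y):=-\frac{(y-x)^2}{2(t-s)}$ and $H_N:=\md+w_N$. Then $h_N=H_N(0,0;\cdot,\cdot)$. Spaces $\Csp(\cdot)$ of continuous functions carry the topology of locally uniform convergence.

\subsection{Rate functions and limit shape}\label{s.rate}
Let $\p(t,x):=-x^2/(2t)$. For $\f\in\Csp(\R)$, write $\omega:=\f-\p(1,\cdot)$ and set
\[
\Ipr(\f):=\int_\R\big(\tfrac12(\omega')^2+\omega\big)\d x
\]
if $\omega$ is nonnegative and locally absolutely continuous, and $\Ipr(\f):=\infty$ otherwise. The backward Hopf--Lax evolution of $\f$ is
\begin{equation}\label{e.hf}
\h_\f(t,x):=\inf_{y\in\R}\Big\{\f(y)+\frac{(y-x)^2}{2(1-t)}\Big\}\quad(0<t<1),\qquad \h_\f(1,\cdot):=\f.
\end{equation}

For $\vec r\in\mathscr R$, let $\f_\star$ be the smallest continuous function that lies above $\p(1,\cdot)$, satisfies $\f_\star(x_i)=r_i$, and is concave on each component of $\R\setminus\{x_1,\dots,x_n\}$. It consists of finitely many line segments and pieces of the parabola, and it is $\Csp^1$ away from the $x_i$. Fix $L>0$ such that $[-L,L]$ contains the $x_i$ and the set $\{\f_\star>\p(1,\cdot)\}$. We define
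\[
\Ikpz(\vec r):=\Ipr(\f_\star)=\int_\R\tfrac12\big((\f_\star')^2-x^2\big)\d x,\qquad \h_\star:=\h_{\f_\star}.
\]
The second expression for $\Ikpz$ follows by integration by parts. Formula \eqref{e.hf} gives the entropy solution, in backward time, of $\partial_t\h=\frac12(\partial_x\h)^2$. Thus these definitions agree with those of \cite{LT23}.

\subsection{Process-level LDP, noise corridors}\label{s.process}
Lin and Tsai explain upper-tail deviations by the noise being large along certain curves, which they call noise corridors. The next theorem shows that all deviations at speed $v$ can be described by such curves.

A \textbf{path} is an $H^1$ function on a closed subinterval of $[0,1]$. A \textbf{corridor density} is a Borel function $\rho:[0,1]\times\R\to[0,\infty)$ that vanishes off the graphs of countably many paths and has finite cost
\[
\cost(\rho):=\kappa\int_0^1\sum_{x\in\R}\rho(t,x)^{3/2}\d t,\qquad \kappa:=\frac{4\sqrt2}3.
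\]
It defines
\begin{equation}\label{e.erho}
\me_\rho(s,x;t,y):=\sup_\gamma\int_s^t\big(\rho(r,\gamma(r))-\tfrac12\dot\gamma(r)^2\big)\d r,
\end{equation}
where $\gamma$ runs over paths from $(s,x)$ to $(t,y)$. Up to normalization, these are the planted network metrics that Das, Dauvergne, and Vir\'ag \cite{DDV24} introduced for the directed landscape.

\begin{thm}\label{t.process}
Under \eqref{e.scaling}, $w_N$ satisfies the LDP in $\Csp(\D)$ with speed $v$ and good rate function
\[
I(w):=\begin{cases}\cost(\rho)&\text{if }\md+w=\me_\rho\text{ for a corridor density }\rho,\\ \infty&\text{otherwise.}\end{cases}
\]
\end{thm}

The proof also shows that $\me_\rho-\md$ always extends continuously to $\D$ and determines $\cost(\rho)$. The passage from Theorem~\ref{t.process} to Theorem~\ref{t.main} rests on the following stability inequality.

\begin{thm}\label{t.stable}
Let $\rho$ be a corridor density, $\h:=\me_\rho(0,0;\cdot,\cdot)$, and $\f:=\h(1,\cdot)$. Then $\h\le\h_\f$ and
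\begin{equation}\label{e.stable}
\cost(\rho)\ \ge\ \Ipr(\f)+\kappa\sup_{(t,x)\in(0,1)\times\R}\frac{(\h_\f(t,x)-\h(t,x))^{3/2}}{\sqrt{1-t}}.
\end{equation}
Conversely, every $\f$ with $\Ipr(\f)<\infty$ arises in this way from a $\rho$ with $\cost(\rho)=\Ipr(\f)$. Consequently, under \eqref{e.scaling}, $h_N(1,\cdot)$ satisfies the LDP in $\Csp(\R)$ with speed $v$ and good rate function $\Ipr$.
\end{thm}

The minimal cost and the minimizing height function were identified by Das and Tsai \cite{DT24}. What is new in \eqref{e.stable} is the last term. Since the inequality is deterministic, it applies to the directed landscape as well.

\subsection{Other initial conditions, symmetry breaking}
The field $w_N$ records all starting points, so Theorem~\ref{t.process} also covers other initial conditions, such as the flat one.

\begin{cor}\label{c.general}
Let $\f_0\in\Csp(\R)$ satisfy $\sup_x\f_0(x)/(1+|x|)<\infty$, and let $h$ solve \eqref{e.kpz} with $h(0,NTx)=\beta\f_0(x)$. Under \eqref{e.scaling}, $\hat h_N(t,y):=\beta^{-1}(h(Tt,NTy)+Tt/24)$ satisfies the LDP in $\Csp((0,1]\times\R)$ with speed $v$ and good rate function
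\[
\h\mapsto\inf\big\{\cost(\rho):\h=\sup\nolimits_x\big(\f_0(x)+\me_\rho(0,x;\cdot,\cdot)\big)\big\}.
\]
\end{cor}

Next, start the SHE from $\delta_{-NT}+\delta_{NT}$ and let $\tilde h_N$ be the height function, scaled as in \eqref{e.hN}. Fix $r>-1/2$. Let $\h_{\star,\pm}$ be the limit shape for a single wedge at $\pm1$ with the value $r$ prescribed at $(1,0)$. It is obtained from Section~\ref{s.rate} by translation. Put
\[
\g_\pm(t,x):=\max\{\h_{\star,\pm}(t,x),\ \p(t,x\pm1)\},
\]
and write $\norm{\cdot}_{(R)}$ for the supremum norm on $[1/R,1]\times[-R,R]$.

\begin{cor}\label{c.break}
Assume \eqref{e.scaling} and let $\tilde\ev_{N,\delta}:=\{|\tilde h_N(1,0)-r|\le\delta\}$. Then
\[
\lim_{\delta\to0}\limsup_N\Big|\frac1v\log\PP[\tilde\ev_{N,\delta}]+\kappa\big(r+\tfrac12\big)^{3/2}\Big|=0.
\]
For $R\ge2$ we have $\norm{\g_+-\g_-}_{(R)}>0$. If $0<\eps<\norm{\g_+-\g_-}_{(R)}$, then for either sign and all small enough $\delta$,
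\[
\lim_N\PP\big[\norm{\tilde h_N-\g_\pm}_{(R)}\le\eps\ \big|\ \tilde\ev_{N,\delta}\big]=\tfrac12.
\]
\end{cor}

Taking $\eps=1/R$ gives Conjecture~1.3 of \cite{LT23} for all large $R$. Some restriction on $R$ is necessary there, since the tolerance must be small enough to tell $\g_+$ from $\g_-$.

\subsection{Ingredients of the proof}
The plan for Theorem~\ref{t.process} comes from \cite{DDV24}: one builds the rate function from one-point tails and the approximate independence of disjoint paths. For the KPZ equation, the work lies in establishing tightness and approximate independence throughout \eqref{e.scaling}. The parameter $\beta$ plays the role of an inverse temperature, and the ratio $v/\beta=N$ is arbitrary.

We first prove a single uniform bound on $w_N$ that fails with probability at most $e^{-Mv}$, for any given $M$. On this event the remaining estimates are deterministic. Equicontinuity follows from the semigroup identity, and confinement of the polymer follows from a quenched reflection principle. We then extract a subsequential LDP and identify its rate function. The LDP for the directed landscape is not used.

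For Theorem~\ref{t.stable}, we write both $\cost$ and $\Ipr$ as integrals over a velocity $b$, in the spirit of the kinetic formulation of conservation laws \cite{LPT94}. For each $b$, we compare the integrands by running particles of alternating signs backward in time and annihilating them in pairs. Inserting one extra pair at the two ends of a competition interface, in the sense of \cite{FP05}, produces the last term of \eqref{e.stable}.

\subsection{Literature}
One-point tails of the KPZ equation were obtained in \cite{CG20a,CG20b,DT21,DG23}, and they are our main inputs. The weak-noise LDP and its deep upper tail were studied in \cite{LT21,GLT23}. The proof in \cite{LT23} relies on the high moments computed in \cite{Tsa23}, and positive moments only detect concave configurations. For times bounded away from zero, Ganguly and Hegde \cite{GH22} proved sharp one- and two-point upper tails, including non-concave cases, together with fixed-time shapes. The conditioned polymer path was studied in \cite{GHZ23}.

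Process-level upper-tail LDPs have been proven for zero-temperature models: for TASEP in \cite{Jen00,Var04,QT21}, for the directed landscape in \cite{DDV24}, and for last passage percolation in \cite{Aga25}. Das and Tsai \cite{DT24} used \cite{DDV24} and PDE methods to prove the directed landscape analog of Theorem~\ref{t.main}, without an explicit rate of concentration. The papers \cite{DDV24,DT24} are the closest to ours. Although the KPZ equation converges in law to the directed landscape as $T\to\infty$ \cite{Wu23}, such convergence does not transfer large deviations and says nothing about bounded $T$.

\subsection{Notation}
A \textbf{segment} is a point $u=(s,x;t,y)\in\D$ with duration $\ell(u):=t-s>0$. The \textbf{chord} of a continuous function $\gamma$ over $[s,t]$ is the segment $\gamma\ch{s,t}:=(s,\gamma(s);t,\gamma(t))$. We write
\[
\Phi(a,\ell):=\kappa\,a_+^{3/2}\ell^{-1/2}=\int_\R\big(a-\tfrac\ell2b^2\big)_+\d b.
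\]
The norm of $L^p(\PP)$ is $\norm{\cdot}_p$. Constants $c$ may change from line to line but never depend on $(N,T)$. We assume $\beta\ge2$ and $v\ge64$ throughout.

\subsection*{Outline}
Section~\ref{s.inputs} lists the known results that we use. Section~\ref{s.conti} proves tightness and localization, and Section~\ref{s.ldp} proves Theorem~\ref{t.process}. Section~\ref{s.shape} proves Theorems~\ref{t.stable} and \ref{t.main}, and Section~\ref{s.other} proves the corollaries. Three technical lemmas are proven in Appendix~\ref{s.tools}.

\section{Inputs and one-point estimates}\label{s.inputs}
\subsection{Known results}
Let $\Upsilon(t):=\log W(0,0;t,0)+t/24$.
\begin{enumerate}[label=(\Alph*),leftmargin=25pt]
\item\label{A} \cite{AKQ14,AJRS22} The field $W$ has a version that is positive and continuous on $\{s\le t\}$ and equals $1$ on $\{s=t\}$. Almost surely, $Z(s,x;t,y)=\int Z(s,x;r,z)Z(r,z;t,y)\d z$ for all $s<r<t$ and $x,y$. For fixed arguments, $Z(s,x;t,y)$ is given by its Wiener chaos series and depends only on the noise in $(s,t)\times\R$. Almost surely there is a probability measure on continuous paths from $(s,x)$ to $(t,y)$, the polymer measure, with finite-dimensional densities $\prod_iZ(t_{i-1},z_{i-1};t_i,z_i)/Z(s,x;t,y)$.
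\item\label{B} \cite{ACQ11,AJRS22} For fixed $s<t$ and $x$, both $W(s,x;t,x+\cdot)$ and $W(s,x+\cdot\,;t,x)$ have the law of $W(0,0;t-s,\cdot)$. This law is invariant under translations and reflection.
\item\label{C} For $t>0$ and $a<b$, given its values at $a$ and $b$, the curve $h_{\mathrm{nw}}(t,\cdot)|_{[a,b]}$ stochastically dominates the standard Brownian bridge with the same endpoints. This is the Gibbs property of the KPZ line ensemble combined with stochastic monotonicity \cite[Thm.~2.15, Lem.~2.6]{CH16}; see also \cite[Sec.~2]{DG23} for short times.
\item\label{D} \cite[Thm.~1.11]{CG20a}, \cite[Thm.~1.1]{CG20b}, \cite[Thm.~1.7]{DG23} There exist $t_0\in(0,1]$ and $c$ such that, for all $z\ge0$,
\begin{align*}
&\PP[\Upsilon(t)\ge t^{1/3}z]\le ce^{-z^{3/2}/c},\quad \PP[\Upsilon(t)\le-t^{1/3}z]\le ce^{-z^{5/2}/c}&&\text{if }t\ge t_0,\\
&\PP[\Upsilon(t)\le-t^{1/4}z]\le ce^{-z^2/c}&&\text{if }t\le t_0.
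\end{align*}
\item\label{E} If $t,z\to\infty$ with $z=O(t^{2/3})$, then $z^{-3/2}\log\PP[\Upsilon(t)>t^{1/3}z]\to-\kappa$. This is \cite[Thm.~1.11(i)]{CG20a} when $zt^{-2/3}\to0$, and the upper-tail LDP of \cite{DT21} when $zt^{-2/3}$ has a positive limit.
\item\label{F} \cite{BC14}, \cite[Sec.~4]{CG20a} For integers $k\ge1$ and $t>0$, the moment $e^{kt/24}\,\EE[Z(0,0;t,0)^k]$ equals
\[
\sum_{m=1}^k\frac{k!}{m!}\sum_{\substack{\lambda_1+\dots+\lambda_m=k\\ \lambda_i\ge1}}\int_{\R^m}\prod_{i<j}\frac{(\lambda_i-\lambda_j)^2+4(z_i-z_j)^2}{(\lambda_i+\lambda_j)^2+4(z_i-z_j)^2}\prod_{i=1}^m\frac{e^{t\lambda_i^3/24-t\lambda_iz_i^2/2}}{2\pi\lambda_i}\d z_i.
\]
\end{enumerate}
The long-time results in \ref{D} and \ref{E} are stated in the references for $\Upsilon(t)-\log\sqrt{2\pi t}$. For $t\ge t_0$, this only shifts $z$ by a bounded amount.

\subsection{Consequences under the scaling}
For a segment $u=(s,x;t,y)$, let $\mathbb E_u$ denote expectation over a Brownian bridge $X$ from $(s,x)$ to $(t,y)$ with variance $1/\beta$ per unit time. By \ref{A}, the function $w=w_N$ almost surely satisfies
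\begin{equation}\label{e.sg}
e^{\beta w(u)}=\mathbb E_u\exp\Big(\beta\sum_{i=1}^mw(X\ch{t_{i-1},t_i})\Big)\quad\text{for all }u\text{ and }s=t_0<\dots<t_m=t.
\end{equation}
The next two lemmas are derived from \ref{B}--\ref{F} in Appendix~\ref{s.tools}.

\begin{lem}\label{l.one}
For every segment $u$ and $a>0$,
\[
\lim_N\tfrac1v\log\PP[w_N(u)>a]=-\Phi(a,\ell(u)),\qquad \lim_N\tfrac1v\log\PP[w_N(u)<-a]=-\infty.
\]
\end{lem}

\begin{lem}\label{l.mom}
Let $M\ge1$ and $p:=Mv$. There is $c=c(M)$ such that, for all segments $u=(s,x;t,y)$ and $u'=(s,x';t,y')$ and all $z\in[0,1]$ with $|x-x'|,|y-y'|\le z$,
\[
\norm{w_N(u)}_p\le c\,\ell(u)^{1/4},\qquad \norm{w_N(u)-w_N(u')}_p\le c\sqrt z/\ell(u).
\]
\end{lem}

\section{Continuity estimates and localization}\label{s.conti}
Let $\good(K,\beta)$ be the set of $w\in\Csp(\D)$ that satisfy \eqref{e.sg} and
\begin{equation}\label{e.good}
|w(s,x;t,y)|\le K(t-s)^{1/8}(1+|x|+|y|)\quad\text{on }\D.
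\end{equation}
We show that $w_N$ belongs to this set with very high probability, and then draw two deterministic consequences.

\subsection{The uniform bound}
\begin{prop}\label{p.good}
For each $M\ge1$ there is $K=K(M)$ such that $\PP[w_N\notin\good(K,\beta)]\le e^{-Mv}$.
\end{prop}
\begin{proof}
Let $p=Mv\ge64$, and allow $c$ to depend on $M$. Take a dyadic interval $[a,b]\subset[0,1]$ of length $\ell=2^{-j}$ and a unit square $Q\subset\R^2$ with integer corners. The grid of mesh $2^{-i}$ in $Q$ has at most $4^{i+1}$ points. Chaining from the grid of mesh $\ell^3$ and using Lemma~\ref{l.mom}, we get
\[
\Big\Vert\sup_{(x,y)\in Q}|w_N(a,x;b,y)|\Big\Vert_p\le c\,\ell^{-6/p}\ell^{1/4}+c\sum_{i>3j}4^{i/p}2^{-i/2}\ell^{-1}\le c\,\ell^{1/4-6/p}.
\]
Let $S$ be the supremum of $|w_N(a,x;b,y)|/((b-a)^{1/8}(1+|x|+|y|))$ over all dyadic intervals and all $x,y$. Summing $p$th powers over squares and intervals gives
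\[
\EE[S^p]\le c^p\sum_{j\ge0}2^{-j(p/8-7)}\sum_Q\sup_Q(1+|x|+|y|)^{-p}\le c_1^p.
\]
Hence $\PP[S>ec_1]\le e^{-Mv}$.

Suppose $S\le ec_1$, and let $s<t$ be dyadic rationals. Split $[s,t]$ into dyadic intervals, at most two of each length, and use this partition in \eqref{e.sg}. With $A:=c(t-s)^{1/8}$, the sum there is bounded in absolute value by $A(1+2|x|+2|y|+2\beta^{-1/2}B^*)$. Here $B^*$ is the maximum modulus of a standard Brownian bridge on $[s,t]$, so $\log\mathbb E_u e^{\lambda B^*}\le c(\lambda+\lambda^2)$ for $\lambda\ge0$. Using this for the upper bound and Jensen's inequality for the lower bound, we obtain $|w_N(u)|\le c(A+A^2)(1+|x|+|y|)$. This is \eqref{e.good} for dyadic $s,t$, and continuity extends it to $\D$.
\end{proof}

\subsection{Exponential tightness}
\begin{prop}\label{p.compact}
Fix $K$.
\begin{enumerate}[label=(\alph*),leftmargin=25pt]
\item The set $\bigcup_{\beta\ge1}\good(K,\beta)$ is relatively compact in $\Csp(\D)$.
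\item If $w^j\in\good(K,\beta_j)$, $\beta_j\to\infty$, and $w^j\to w$, then $\me:=\md+w$ satisfies
\begin{equation}\label{e.comp}
\me(s,x;t,y)=\max_{z\in\R}\{\me(s,x;r,z)+\me(r,z;t,y)\},\qquad s<r<t.
\end{equation}
\end{enumerate}
\end{prop}
\begin{proof}
Let $w\in\good(K,\beta)$ and $|x|,|y|\le R$, and consider \eqref{e.sg} with $m\le3$. The left side is at least $e^{-\beta K(1+2R)}$, and the integrand is at most $e^{3\beta K(1+2\sup|X|)}$. The bridge satisfies $\sup|X|>R+z$ with probability at most $2e^{-2\beta z^2}$. So there is $B_0=B_0(K,R)\ge R+1$ such that, for $B\ge B_0$, the event $\{\sup|X|>B\}$ contributes at most a fraction $e^{-\beta B}$ of the expectation. Restricting the intermediate points $X(t_i)$ to $[-B,B]$ therefore changes $\beta^{-1}\log$ of the expectation by at most $2e^{-\beta B}$.

For (b), take $m=2$ and make this restriction. Laplace's method gives \eqref{e.comp} with the maximum over $|z|\le B$. This holds for every $B\ge B_0$, which proves (b).

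For (a), it suffices by \eqref{e.good} to prove equicontinuity. Take $u,u'\in\D$ with spatial coordinates in $[-R,R]$ and $|u-u'|\le\tau/2$. If $\ell(u)\le3\tau$, both $|w(u)|$ and $|w(u')|$ are at most $K(4\tau)^{1/8}(1+2R)$. Otherwise, apply \eqref{e.sg} to both $u$ and $u'$ with the same intermediate times $s+\tau$ and $t-\tau$, and restrict the intermediate points to $[-B,B]$. The middle term of the sum is the same function in both cases. Each outer term is at most $K(2\tau)^{1/8}(1+2B)$ in absolute value. On $[-B,B]^2$, the logarithms of the two Gaussian densities differ by at most $\beta c(\tau,B)|u-u'|$. Thus
\[
|w(u)-w(u')|\le4e^{-B}+4K(2\tau)^{1/8}(1+2B)+c(\tau,B)|u-u'|.
\]
Choose $B$ large, then $\tau$ small, and then $|u-u'|$ small.
\end{proof}

\subsection{Localization}
Let $\mathbb Q_u$ be the polymer measure for the segment $u=(s,x;t,y)$, in scaled coordinates. Given $\theta>0$, define
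\[
w_N^\loc(u):=w_N(u)+\tfrac1\beta\log\mathbb Q_u\big[\sup\nolimits_{[s,t]}|X-x|<2\theta\big]\le w_N(u).
\]
The following standard fact is proven in Appendix~\ref{s.tools}.

\begin{lem}\label{l.meas}
The variable $w_N^\loc(u)$ is measurable with respect to the noise in the box $(s,t)\times(x-2\theta,x+2\theta)$, in scaled coordinates.
\end{lem}

\begin{prop}\label{p.loc}
Given $K,R,\theta$, there is $\tau>0$ with the following property. If $|x|\le R$, $|y-x|\le\theta$, and $\ell(u)\le\tau$, then $w_N^\loc(u)\ge w_N(u)-\beta^{-1}\log2$ almost surely on $\{w_N\in\good(K,\beta)\}$.
\end{prop}
\begin{proof}
Let $z:=x+2\theta$, and let $y':=2z-y$ be the reflection of $y$ in $z$. Consider
\[
m(r):=\exp\big(\beta H_N(r,X(r);t,y')-\beta H_N(r,X(r);t,y)\big),\qquad r\in[s,t).
\]
This is the ratio of the fundamental solutions from $(r,X(r))$ to $(t,y')$ and to $(t,y)$. By \ref{A}, it is a positive continuous martingale under $\mathbb Q_u$.

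Put $K':=K(1+2R+7\theta)$. Since $y'-x\ge3\theta$, the bound \eqref{e.good} gives $m(s)\le\exp(2\beta K'-4\beta\theta^2/\ell(u))$. When $X(r)=z$, the two $\md$ terms in $m(r)$ cancel, so $m(r)\ge e^{-2\beta K'}$. Doob's inequality yields
\[
\mathbb Q_u[X\text{ hits }z]\le\exp\big(4\beta K'-4\beta\theta^2/\ell(u)\big),
\]
which is at most $e^{-\beta}$ if $\tau$ is small. The level $x-2\theta$ is treated in the same way, and $2e^{-\beta}\le1/2$.
\end{proof}

\section{The process-level LDP}\label{s.ldp}
By Propositions~\ref{p.good} and \ref{p.compact}, $w_N$ is exponentially tight in the Polish space $\Csp(\D)$. Hence every subsequence has a further subsequence along which $w_N$ satisfies the LDP with speed $v$ and some good rate function $J$ \cite[Lem.~4.1.23]{DZ98}. We work along such a subsequence. To prove Theorem~\ref{t.process}, it is enough to show that $J=I$.

\subsection{First properties of $J$}
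\begin{lem}\label{l.J}
Suppose $J(w)<\infty$. Then $w\ge0$, the function $\me=\md+w$ satisfies \eqref{e.comp}, and
\begin{equation}\label{e.holder}
\sum_iw(u_i)\le(J(w)/\kappa)^{2/3}\Big(\sum_i\ell(u_i)\Big)^{1/3}
\end{equation}
for any finitely many segments $u_i$ whose time intervals have disjoint interiors.
\end{lem}
\begin{proof}
Every open set $O\ni w$ satisfies
\begin{equation}\label{e.open}
\liminf_N\tfrac1v\log\PP[w_N\in O]\ge-J(w).
\end{equation}
The second limit in Lemma~\ref{l.one} therefore forces $w\ge0$. Next, take $M=J(w)+1$. By \eqref{e.open} and Proposition~\ref{p.good}, each $O$ meets $\good(K(M),\beta)$ for arbitrarily large $\beta$. Proposition~\ref{p.compact}(b) then gives \eqref{e.comp}.

Finally, take $O=\{w':w'(u_i)>w(u_i)-\eps\text{ for all }i\}$. The variables $w_N(u_i)$ are independent, so Lemma~\ref{l.one} and $\eps\to0$ give $\sum_i\Phi(w(u_i),\ell(u_i))\le J(w)$. H\"older's inequality turns this into \eqref{e.holder}.
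\end{proof}

\begin{lem}\label{l.dec}
Take $M\ge1$ and finitely many paths with pairwise disjoint graphs. There is $\tau>0$ with the following property. Partition the domain of each path with mesh at most $\tau$, and let $u_1,\dots,u_k$ be all the resulting chords.
\begin{enumerate}[label=(\alph*),leftmargin=25pt]
\item If $J(w)<M$, then $\sum_i\Phi(w(u_i),\ell(u_i))\le J(w)$.
\item If $a_i\ge0$ and $\Sigma:=\sum_i\Phi(a_i,\ell(u_i))<M$, then some $w$ satisfies $J(w)\le\Sigma$ and $w(u_i)\ge a_i$ for all $i$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose $\theta$ so that distinct graphs are at distance at least $10\theta$, and choose $R$ bounding all the paths. Take $\tau\le\theta$ so small that Proposition~\ref{p.loc} applies with $K=K(M)$ and that each path moves by at most $\theta$ in time $\tau$. The boxes of the $u_i$ are then disjoint, so the $w_N^\loc(u_i)$ are independent by Lemma~\ref{l.meas}. Once $\beta^{-1}\log2<\eps$, Propositions~\ref{p.good} and \ref{p.loc} give
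\begin{align*}
\PP[w_N(u_i)>w(u_i)-\eps\text{ for all }i]&\le e^{-Mv}+\prod_i\PP[w_N(u_i)>w(u_i)-2\eps],\\
\PP[w_N(u_i)\ge a_i\text{ for all }i]&\ge\prod_i\big(\PP[w_N(u_i)>a_i+\eps]-e^{-Mv}\big)_+.
\end{align*}
Apply Lemma~\ref{l.one} and send $\eps\to0$. The first bound and \eqref{e.open} give (a). The second bound and the LDP upper bound show that $\inf J\le\Sigma$ on the closed set $\{w:w(u_i)\ge a_i\text{ for all }i\}$. The infimum is attained because $J$ is good.
\end{proof}

We will apply this lemma to the following decomposition. Given countably many paths $\gamma_1,\gamma_2,\dots$, remove from each $\gamma_j$ its endpoints and the times at which it meets an earlier path. The remaining times form countably many open intervals. We call the restrictions to these intervals \textbf{arcs}. The arcs have disjoint graphs, and they cover the graphs of the $\gamma_j$ up to countably many points.

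\subsection{From finite rate to a corridor density}
Fix $w$ with $J(w)<\infty$ and let $\me=\md+w$. For a path $\gamma$ and $s<t$ in its domain, define
\[
\Lambda_\gamma(s,t):=\inf_{s=t_0<\dots<t_m=t}\ \sum_i\me(\gamma\ch{t_{i-1},t_i}).
\]
By \eqref{e.comp}, refining a partition cannot increase the sum. Hence $\Lambda_\gamma$ is additive over adjacent intervals.

\begin{prop}\label{p.rep}
There is a corridor density $\rho$ with $\cost(\rho)\le J(w)$ such that
\begin{equation}\label{e.length}
\Lambda_\gamma(s,t)=\int_s^t\big(\rho(r,\gamma(r))-\tfrac12\dot\gamma(r)^2\big)\d r\quad\text{for every path }\gamma.
\end{equation}
Moreover, $\me=\me_\rho$, and the supremum in \eqref{e.erho} is attained.
\end{prop}
\begin{proof}
\emph{Step 1: a density along each path.}
The additive function $A(s,t):=\Lambda_\gamma(s,t)+\frac12\int_s^t\dot\gamma^2$ is nonnegative, because $\me\ge\md$. The sum of $\md$ over the chords of a partition tends to $-\frac12\int\dot\gamma^2$ as the mesh tends to zero. Thus \eqref{e.holder} gives $\sum_jA(s_j,t_j)\le(J(w)/\kappa)^{2/3}(\sum_j(t_j-s_j))^{1/3}$ for disjoint intervals. So $A$ is absolutely continuous, and $A(s,t)=\int_s^t\rho_\gamma$ for a Borel function $\rho_\gamma$ with values in $[0,\infty)$.

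\emph{Step 2: consistency.}
We claim that
\begin{equation}\label{e.deriv}
\rho_\gamma(t)=\lim_{\tau\downarrow0}\tau^{-1}w(\gamma\ch{t,t+\tau})\quad\text{for a.e. }t.
\end{equation}
The function $\Delta(s,t):=\me(\gamma\ch{s,t})-\Lambda_\gamma(s,t)$ is nonnegative and superadditive, and its sums over partitions of the domain have infimum zero. Suppose that $\limsup_{\tau\downarrow0}\Delta(t,t+\tau)/\tau>\eps$ on a set of measure $a>0$. Given any partition, Vitali's covering theorem provides disjoint intervals of total length at least $a/2$, each inside one cell, on each of which $\Delta$ exceeds $\eps$ times the length. The sum of $\Delta$ over the partition is then at least $\eps a/2$, a contradiction. Hence $\Delta(t,t+\tau)/\tau\to0$ for a.e.\ $t$, and \eqref{e.deriv} follows by Lebesgue differentiation.

For two paths, all but countably many points of $\{\gamma=\gamma'\}$ are limits of this set from the right. By \eqref{e.deriv}, $\rho_\gamma=\rho_{\gamma'}$ a.e.\ on $\{\gamma=\gamma'\}$.

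\emph{Step 3: the cost.}
Take finitely many paths $\gamma_i$ with disjoint graphs, and partitions with mesh tending to zero. On a cell $[s,t]$ of $\gamma_i$,
\[
\frac{w(\gamma_i\ch{s,t})}{t-s}\ge\frac1{t-s}\int_s^t\big(\rho_{\gamma_i}-\tfrac12\dot\gamma_i^2\big)+\frac12\Big(\frac{\gamma_i(t)-\gamma_i(s)}{t-s}\Big)^2.
\]
The step function defined by the right side converges a.e.\ to $\rho_{\gamma_i}$. Lemma~\ref{l.dec}(a) and Fatou's lemma give $\kappa\sum_i\int\rho_{\gamma_i}^{3/2}\le J(w)$.

For a countable family $\Gamma$ of paths, define $\rho_\Gamma(t,\gamma(t)):=\rho_\gamma(t)$ along each arc of each $\gamma\in\Gamma$, and $\rho_\Gamma:=0$ elsewhere. Exhausting the arcs by finitely many compact pieces shows that $\cost(\rho_\Gamma)\le J(w)$. By Step~2, $\cost(\rho_\Gamma)$ does not depend on the enumeration of $\Gamma$ and increases with $\Gamma$. Its supremum is therefore attained by the union of a maximizing sequence. Let $\rho:=\rho_\Gamma$ for such a $\Gamma$.

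Adding a path $\gamma$ to $\Gamma$ cannot increase the cost, so $\rho_\gamma=0$ a.e.\ off the graphs of $\Gamma$. Together with Step~2, this gives $\rho_\gamma(t)=\rho(t,\gamma(t))$ a.e., which is \eqref{e.length}.

\emph{Step 4: maximizing paths.}
Since $\Lambda_\gamma(s,t)\le\me(\gamma\ch{s,t})$, we have $\me_\rho\le\me$. Conversely, fix $u=(s,x;t,y)$. Apply \eqref{e.comp} repeatedly at midpoints to define $\gamma$ on the dyadic points of $[s,t]$, so that the sum of $\me$ over the chords at each dyadic level equals $\me(u)$. The polygonal interpolation at each level has energy $\frac12\int\dot\gamma^2$ equal to the sum of $w$ over its chords minus $\me(u)$. This is bounded by \eqref{e.holder}, so $\gamma$ extends to an $H^1$ path.

For any partition by dyadic points, the sum of $\me$ lies between a dyadic-level sum and $\me(u)$, and so equals $\me(u)$. By continuity the same holds for every partition. Thus $\Lambda_\gamma(s,t)=\me(u)$.
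\end{proof}

\subsection{Completing the proof of Theorem~\ref{t.process}}
Let $\sigma$ be any corridor density, and let $\gamma_1,\gamma_2,\dots$ be the arcs of a family of paths that carries it. At stage $j$, take a compact piece of each of the first $j$ arcs, in such a way that the pieces exhaust the arcs as $j\to\infty$. Partition the pieces with mesh at most $1/j$, and finely enough for Lemma~\ref{l.dec} with $M=\cost(\sigma)+1$. To the chord $\gamma_i\ch{s,t}$ assign the number $a=\int_s^t\sigma(r,\gamma_i(r))\d r$.

By Jensen's inequality, $\Sigma\le\cost(\sigma)$. Lemma~\ref{l.dec}(b) thus provides $w^j$ with $J(w^j)\le\cost(\sigma)$ and
\begin{equation}\label{e.plant}
(\md+w^j)(\gamma_i\ch{s,t})\ge\int_s^t\big(\sigma(r,\gamma_i(r))-\tfrac12\dot\gamma_i(r)^2\big)\d r
\end{equation}
on every cell. By \eqref{e.comp}, the same inequality holds on unions of consecutive cells.

The level sets of $J$ are compact, so the $w^j$ have a limit point $w$ with $J(w)\le\cost(\sigma)$. By continuity, $w$ satisfies \eqref{e.plant} for all $s<t$ in the domain of each arc. Hence so does $\Lambda_{\gamma_i}(s,t)$. Let $\rho$ be the density that Proposition~\ref{p.rep} assigns to $w$. Then \eqref{e.length} gives $\rho(t,\cdot)\ge\sigma(t,\cdot)$ for a.e.\ $t$. On the other hand,
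\[
\cost(\rho)\le J(w)\le\cost(\sigma)<\infty.
\]
It follows that $\rho(t,\cdot)=\sigma(t,\cdot)$ for a.e.\ $t$. Therefore $\me_\sigma=\me_\rho=\md+w$ and $J(w)=\cost(\sigma)$.

This shows that $I$ is well defined and that $J=I$ wherever $I$ is finite. By Proposition~\ref{p.rep}, $I$ is finite wherever $J$ is. Hence $J=I$.\qed

\section{The limit shape}\label{s.shape}
By Section~\ref{s.ldp}, every $\me_\rho$ satisfies \eqref{e.comp}, the difference $\me_\rho-\md$ is nonnegative and bounded, and the supremum in \eqref{e.erho} is attained. In this section, a \textbf{geodesic} is a maximizing path that starts from $(0,0)$. Write $\h=\me_\rho(0,0;\cdot,\cdot)$ and $\f=\h(1,\cdot)$. Initial pieces of geodesics are geodesics, so $\h(t,\gamma(t))=\int_0^t(\rho-\frac12\dot\gamma^2)$ along each of them. The inequality $\h\le\h_\f$ follows from \eqref{e.comp} and $\me_\rho\ge\md$.

\subsection{Annihilating particles}
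For $b\in\R$, set $g_b(t,x):=\h(t,x)+bx-b^2t/2$. A \textbf{configuration} is a list $z_0\le\dots\le z_{2k}$ with $k\ge0$. Its \textbf{value} at time $t$ is $\sum_i(-1)^ig_b(t,z_i)$. Let $V_b(\f)$ be the supremum of the values at time $1$. It depends only on $b$ and $\f$, is lower semicontinuous in $b$, and is at least $g_b(1,b)\ge0$.

\begin{prop}\label{p.ann}
For every $(t_*,x_*)\in(0,1)\times\R$,
\[
\cost(\rho)\ge\int_\R V_b(\f)\d b+\Phi\big((\h_\f-\h)(t_*,x_*),\,1-t_*\big).
\]
\end{prop}
\begin{proof}
Let $\gamma_i$ be the arcs that carry $\rho$. Let $\nu_b$ be the measure on their graphs whose density in time along $\gamma_i$ is $(\rho-\frac12(\dot\gamma_i-b)^2)_+$, and let $|\nu_b|$ be its total mass. The integral formula for $\Phi$ gives
\begin{equation}\label{e.layer}
\int_\R|\nu_b|\d b=\cost(\rho).
\end{equation}
We use two properties of $g_b$.
\begin{enumerate}[label=(\roman*),leftmargin=25pt]
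\item Along a line of velocity $b$, the function $g_b$ is nondecreasing in $t$. This follows from \eqref{e.comp} and $\me_\rho\ge\md$.
\item Along a piece of a geodesic $\gamma$, the function $g_b$ increases by at most the $\nu_b$-measure of the graph of that piece. Indeed, its derivative is $\rho-\frac12(\dot\gamma-b)^2$, and $\dot\gamma=\dot\gamma_i$ a.e.\ on $\{\gamma=\gamma_i\}$.
\end{enumerate}

\emph{Step 1: the dynamics.}
Evolve a configuration backward in time as follows. Each particle of even index follows a geodesic, and each particle of odd index follows a line of velocity $b$. Whenever two consecutive particles occupy the same position, delete both. A deletion changes neither the value nor the parities of the surviving particles.

There are finitely many deletions, and between them the particles are strictly ordered. The graphs traced by the even particles are therefore disjoint, apart from finitely many points. By (i) and (ii), the value at the starting time exceeds the value at any earlier time by at most the $\nu_b$-measure of the union of these traces.

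As $t\to0$, the even particles approach the origin, and $g_b\to0$ along them. An odd particle that is never deleted stays between two even ones. It must then follow the line $x=bt$, on which $g_b\ge0$. Thus the value has nonpositive $\limsup$ as $t\to0$, and
\begin{equation}\label{e.value}
\text{every configuration has value at most }\nu_b([0,t]\times\R)\text{ at time }t.
\end{equation}
In particular, $V_b(\f)\le|\nu_b|$.

\emph{Step 2: the interface.}
Let $Y_-$ be the set of $y$ such that some geodesic $\gamma$ to $(1,y)$ has $\gamma(t_*)\le x_*$, and fix one such geodesic for each $y\in Y_-$. Let $Y_+:=\R\setminus Y_-$. Both sets are nonempty, because the boundedness of $\me_\rho-\md$ makes $|\gamma(t_*)-t_*y|$ bounded.

The geodesic fixed for $y\in Y_-$ cannot meet a geodesic to $y'\in Y_+$ during $[t_*,1]$. Otherwise, switching from the first to the second at the meeting point would show that $y'\in Y_-$. In particular $y<y'$. So there is a point $y_*$, independent of $b$, with $(-\infty,y_*)\subset Y_-$ and $(y_*,\infty)\subset Y_+$.

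\emph{Step 3: the extra pair.}
Take a configuration at time $1$ that avoids $y_*$, and call its value $V$. Exactly one side of $y_*$ contains an even number of particles, possibly zero. On that side, insert a particle at a point $y$ that is closer to $y_*$ than all the others. Each side is now a configuration by itself. The old particles keep their parities, and the new one is even. The two values add up to $V+g_b(1,y)$.

Evolve the two configurations separately back to time $t_*$, using the geodesics fixed in Step~2 for the left one. By Step~2, the traces of their even particles are disjoint. The outermost particles of a configuration are even. Hence at time $t_*$ the left configuration lies in $(-\infty,x_*]$ and the right one lies in $(x_*,\infty)$. Inserting an odd particle at $x_*$ joins them into one configuration, to which \eqref{e.value} applies. Altogether,
\[
V+g_b(1,y)-g_b(t_*,x_*)\le|\nu_b|.
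\]
Let $y\to y_*$ and take the supremum over configurations; by continuity, avoiding $y_*$ is no restriction. Combining the result with $V_b(\f)\le|\nu_b|$ gives
\begin{equation}\label{e.gain}
V_b(\f)+\big(g_b(1,y_*)-g_b(t_*,x_*)\big)_+\le|\nu_b|.
\end{equation}
Let $\ell=1-t_*$. By \eqref{e.hf}, $\f(y_*)\ge\h_\f(t_*,x_*)-(y_*-x_*)^2/(2\ell)$, and hence
\[
g_b(1,y_*)-g_b(t_*,x_*)\ge(\h_\f-\h)(t_*,x_*)-\frac\ell2\Big(b-\frac{y_*-x_*}\ell\Big)^2.
\]
Insert this into \eqref{e.gain}, integrate over $b$, and use \eqref{e.layer}.
\end{proof}

\subsection{The profile energy}
Let $\f\ge\p(1,\cdot)$ be continuous. Given $x_1<\dots<x_n$, build $\f_\star$ from the values $r_i=\f(x_i)$. Write $\omega_\star:=\f_\star-\p(1,\cdot)$ and $\phi:=\f-\f_\star$. Note that $\phi(x_i)=0$ and that $\phi\ge0$ on $\{\omega_\star=0\}$.

\begin{lem}\label{l.energy}
We have $\int_\R V_b(\f)\d b\ge\Ipr(\f_\star)$. If $\Ipr(\f)<\infty$, then
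\begin{equation}\label{e.pyth}
\Ipr(\f)-\Ipr(\f_\star)=\int_\R\tfrac12(\phi')^2+\int_{\{\omega_\star=0\}}\phi\ \ge0.
\end{equation}
\end{lem}
\begin{proof}
Away from the $x_i$, the derivative $\omega_\star'$ is locally Lipschitz, with $\omega_\star''=\mathbf 1_{\{\omega_\star>0\}}$ a.e. Since $\phi(x_i)=0$, integration by parts gives $\int\omega_\star'\phi'=-\int_{\{\omega_\star>0\}}\phi$. Expanding the square in $\Ipr(\f)$ now yields \eqref{e.pyth}.

For the first claim, discard the finitely many $b$ for which $-b$ is the slope of a linear piece of $\f_\star$. The function $G(x):=\f_\star(x)+bx-b^2/2$ then has finitely many local extrema $z_0<\dots<z_{2k}$, with maxima at the even indices. By concavity, the minima lie among the $x_i$, where $\f=\f_\star$. The maxima lie among the $x_i$ or in $\{\omega_\star=0\}$, where $\f\ge\f_\star$. Hence, for large $B$,
\[
V_b(\f)\ge\sum_i(-1)^iG(z_i)=G(-B)+\int_{-B}^B(G')_+=\int_\R\big((\omega_\star'+b-x)_+-(b-x)_+\big)\d x.
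\]
For large $B'$, the integral of the right side over $|b|\le B'$ is $\int(\frac12(\omega_\star')^2+(B'-x)\omega_\star')\d x$, which equals $\Ipr(\f_\star)$. Since $V_b(\f)\ge0$, the claim follows.
\end{proof}

\subsection{The optimal corridors}
The density in the next proposition is the one found in \cite{DT24}. It lives on the shocks of $\h_\star$, as predicted in \cite{LT23}.

\begin{prop}\label{p.opt}
For every $\vec r\in\mathscr R$, there is a corridor density $\rho_\star$ with $\me_{\rho_\star}(0,0;1,\cdot)=\f_\star$ and $\cost(\rho_\star)=\Ikpz(\vec r)$.
\end{prop}
\begin{proof}
Completing the square in \eqref{e.hf} gives
\[
\h_\star(t,x)=\p(t,x)+\min_y\Big\{\omega_\star(y)+\frac t{2(1-t)}\Big(y-\frac xt\Big)^2\Big\}.
\]
Thus $\h_\star=\p$ for $|x|\ge Lt$, and $0\le\h_\star-\p\le L^2t/(2(1-t))$. In particular, $\h_\star(t,\gamma(t))\to0$ as $t\to0$ along every path from the origin.

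Let $U:=\partial_x\h_\star$. Its left and right limits $U_-\ge U_+$ equal $(x-y)/(1-t)$ for the smallest and the largest minimizer $y$, respectively. For $|x|\le Lt$ the minimizers lie in $[-L,L]$, and the first-order condition shows that $U_\pm$ are bounded on this cone.

The function $U(1-s,x)$ is the entropy solution of $\partial_sU+\partial_x(U^2/2)=0$ with data $\f_\star'$. The theory for bounded data applies, since replacing $\f_\star$ by its tangent lines outside $[-L',L']$, for $L'>L$, does not change $\h_\star$ on $\{|x|\le L't\}$. We use three classical facts; see \cite[Chs.~4, 10, 11]{Daf16}.
\begin{itemize}[leftmargin=20pt]
\item $U$ is locally of bounded variation, and $\{U_->U_+\}$ is covered by countably many Lipschitz graphs, the shocks.
\item The measure $\partial_t(U^2/2)-\partial_x(U^3/3)$ lives on the shocks, with density $(U_--U_+)^3/12$ in time.
\item From each point $(1,y)$, a locally Lipschitz curve with $\dot\gamma=-\bar U$ a.e.\ runs backward in $t$. Here $\bar U:=(U_-+U_+)/2$.
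\end{itemize}

Set $\rho_\star:=(U_--U_+)^2/8$ for $0<t<1$, so that $\kappa\rho_\star^{3/2}=(U_--U_+)^3/12$. The function $E(t):=\int\frac12(U^2-x^2/t^2)\d x$ tends to $0$ as $t\to0$ and to $\Ikpz(\vec r)$ as $t\to1$. Outside the cone, $U$ agrees with the smooth solution $-x/t$. The second fact therefore gives $\cost(\rho_\star)=E(1^-)-E(0^+)=\Ikpz(\vec r)$.

For a minimizer $y$, the smooth function $\f_\star(y)+(y-x)^2/(2(1-t))$ touches $\h_\star$ from above. Hence, along any path and for a.e.\ $t$, the derivative of $\h_\star(t,\gamma(t))$ equals $\frac12U_\pm^2+U_\pm\dot\gamma$ for both signs. Averaging the two expressions gives
\[
\tfrac{\mathrm d}{\mathrm dt}\h_\star(t,\gamma(t))=\rho_\star-\tfrac12\dot\gamma^2+\tfrac12(\dot\gamma+\bar U)^2.
\]
Integrating shows that $\me_{\rho_\star}(0,0;1,y)\le\f_\star(y)$. Along the curve in the third fact, $\gamma(t)/t$ is constant while the curve is outside the cone. So this curve satisfies $|\gamma(t)|\le\max\{L,|y|\}t$, has bounded speed, and starts from the origin. It achieves equality.
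\end{proof}

\subsection{Proof of Theorem~\ref{t.stable}}
For a continuous $\f\ge\p(1,\cdot)$, let $\f^j$ be the function $\f_\star$ built from the values of $\f$ on $2^{-j}\mathbb Z\cap[-j,j]$. If $\sup_j\Ipr(\f^j)<\infty$, the $\f^j$ are locally bounded in $H^1$. They then converge to $\f$ locally uniformly, and weak lower semicontinuity gives $\Ipr(\f)\le\sup_j\Ipr(\f^j)$. By Lemma~\ref{l.energy}, it follows that $\int V_b(\f)\d b\ge\Ipr(\f)$. Proposition~\ref{p.ann} now yields \eqref{e.stable}.

Suppose $\Ipr(\f)<\infty$. By \eqref{e.pyth}, $\Ipr(\f^j)\le\Ipr(\f)$, so $\f^j\to\f$. By Proposition~\ref{p.opt}, each $\f^j$ is the terminal profile of a density of cost at most $\Ipr(\f)$. The level sets of $I$ are compact, so the same is true of $\f$. By \eqref{e.stable}, the cost equals $\Ipr(\f)$. The LDP for $h_N(1,\cdot)$ follows from Theorem~\ref{t.process} by contraction.\qed

\subsection{Proof of Theorem~\ref{t.main}}
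By Theorem~\ref{t.stable}, \eqref{e.pyth}, and contraction, $(h_N(1,x_i))_{i=1}^n$ satisfies the LDP with the good rate function that equals $\Ikpz$ on $\mathscr R$ and $\infty$ elsewhere. This gives \eqref{e.main1}.

For $\delta\ge0$, let $F_\delta$ be the set of $w\in\Csp(\D)$ for which $\h=(\md+w)(0,0;\cdot,\cdot)$ satisfies
\[
\max_i|\h(1,x_i)-r_i|\le\delta,\qquad \sup_{(0,1]\times[-R,R]}|\h-\h_\star|\ge\eps.
\]
These sets are closed and $I$ is good, so $\inf_{F_\delta}I\to\inf_{F_0}I$ as $\delta\to0$. Hence the left side of \eqref{e.main2} is at most $\Ikpz(\vec r)-\inf_{F_0}I$.

Take $w\in F_0$ with $D:=I(w)-\Ikpz(\vec r)<\infty$, and let $\f=\h(1,\cdot)$ and $\phi=\f-\f_\star$. By \eqref{e.stable} and \eqref{e.pyth},
\[
0\le\h_\f-\h\le(D/\kappa)^{2/3},\qquad \int_\R\tfrac12(\phi')^2+\int_{|x|\ge L}\phi\le D.
\]
Since $\phi(x_1)=0$, the Cauchy--Schwarz inequality gives $|\phi|\le2\sqrt{LD}$ on $[-L,L]$. Outside this interval, $\phi\ge0$ and $|(\phi^{3/2})'|\le\frac2\kappa(\frac12(\phi')^2+\phi)$. Hence $\sup|\phi|\le2\sqrt{LD}+(2D/\kappa)^{2/3}$. Also, $|\h_\f-\h_\star|\le\sup|\phi|$ by \eqref{e.hf}. Therefore
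\[
\eps\le2\sqrt{LD}+(1+2^{2/3})(D/\kappa)^{2/3}\le2\sqrt{LD}+2D^{2/3}.
\]
One of the last two terms is at least $\eps/2$, so $D\ge\min\{\eps^2/(16L),\eps^{3/2}/8\}$. This proves \eqref{e.main2}.\qed

\section{Other initial conditions}\label{s.other}
\subsection{Proof of Corollary~\ref{c.general}}
The SHE is linear, so
\[
e^{\beta\hat h_N(t,y)}=\sqrt{\beta/(2\pi t)}\int_\R e^{\beta(\f_0(x)+H_N(0,x;t,y))}\d x.
\]
For $B\le\infty$, let $\Psi_B(w):=\sup_{|x|\le B}(\f_0(x)+(\md+w)(0,x;\cdot,\cdot))$. This map is continuous when $B$ is finite. Fix $K$ and $R$. On $\{w_N\in\good(K,\beta)\}$, the bound \eqref{e.good} makes the region $|x|>B$ negligible in the integral once $B\ge B(K,R)$. Laplace's method and the equicontinuity from Proposition~\ref{p.compact}(a) then give $\norm{\hat h_N-\Psi_B(w_N)}_{(R)}\to0$, uniformly on this event.

By Proposition~\ref{p.good}, the $\Psi_B(w_N)$ are thus exponentially good approximations of $\hat h_N$. On a level set of $I$, the functions $w$ are uniformly bounded by \eqref{e.holder}, so $\norm{\Psi_B(w)-\Psi_\infty(w)}_{(R)}=0$ there for large $B$. The corollary follows from \cite[Thm.~4.2.23]{DZ98}.\qed

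\subsection{Proof of Corollary~\ref{c.break}}
The function $\tilde h_N$ is within $\beta^{-1}\log2$ of $\max_\pm H_N(0,\pm1;\cdot,\cdot)$. By contraction, it satisfies the LDP with good rate function $\h\mapsto\inf\{\cost(\rho):\h=\max_\pm\me_\rho(0,\pm1;\cdot,\cdot)\}$.

Suppose $\h(1,0)=r$. Then some path $\gamma$ from $(0,1)$ or $(0,-1)$ to $(1,0)$ satisfies
\[
r=\int_0^1\rho(t,\gamma(t))\d t-\frac12\int_0^1\dot\gamma^2\d t\le(\cost(\rho)/\kappa)^{2/3}-\frac12.
\]
Equality forces $\gamma$ to be straight. It also forces $\rho$ to equal $r+\frac12$ on $\gamma$ and to vanish elsewhere, for a.e.\ $t$. Call the two resulting densities $\rho_\pm$.

By Theorem~\ref{t.stable} and \eqref{e.pyth}, translated in space, $\me_{\rho_-}(0,-1;\cdot,\cdot)=\h_{\star,-}$. Now consider a path from $(0,1)$ to $(t,x)$. If it misses the corridor of $\rho_-$, it collects at most $\p(t,x-1)$ in \eqref{e.erho}. If it first meets the corridor at time $s$, it has collected at most $-(2-s)^2/(2s)<rs$ by then. It is then beaten by the path that follows the corridor from $(0,-1)$ up to time $s$. Hence $\rho_-$ produces the height function $\g_-$, and likewise $\rho_+$ produces $\g_+$.

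So the minimal rate on $\{\h(1,0)=r\}$ is $\kappa(r+\frac12)^{3/2}$, and it is attained exactly at $\g_\pm$. This proves the first assertion. The two minimizers are distinct, because
\[
\g_-(\tfrac12,-\tfrac12)\ge\tfrac r2>\max\{\tfrac r2-2,-\tfrac14\}\ge\g_+(\tfrac12,-\tfrac12).
\]

Choose $0<\eps'<\min\{\eps,\norm{\g_+-\g_-}_{(R)}-\eps\}$. The events $\{\norm{\tilde h_N-\g_\pm}_{(R)}<\eps'\}$ are disjoint, and they have the same conditional probability by reflection symmetry. The rate function is good, so for small $\delta$ the conditional probability of their union tends to one. On this union, the events with tolerances $\eps'$ and $\eps$ coincide. This proves the last assertion.\qed

\appendix
\section{Proofs of the technical lemmas}\label{s.tools}
We first record two consequences of \ref{F}. All terms there are nonnegative, so keeping only $m=1$ gives a lower bound. For an upper bound, replace the cross factors by $1$ and use $\sum\lambda_i^3\le k^3$ and $k!/m!\le k^{k-m}$. There are $\binom{k-1}{m-1}$ choices of $\lambda$ for each $m$. After multiplying by $(2\pi t)^{k/2}$, we obtain
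\begin{equation}\label{e.mom}
e^{-k}k^{-1/2}(2\pi k^2t)^{(k-1)/2}\le e^{-tk^3/24}\,\EE\big[e^{k\Upsilon(t)}\big]\le\big(1+k\sqrt{2\pi t}\big)^{k-1}.
\end{equation}
In the next two proofs, $\ell=\ell(u)$ and $t=T\ell$. By \ref{B}, $w_N(u)$ has the law of $\Upsilon(t)/\beta$.

\begin{proof}[Proof of Lemma~\ref{l.one}]
By \ref{D}, $\PP[\Upsilon(t)<-a\beta]$ is at most $c\exp(-a^{5/2}v^{5/3}/c)$ if $t\ge t_0$, and at most $c\exp(-a^2v\sqrt\beta/c)$ if $t\le t_0$. This gives the second limit.

For the first limit, we may pass to a subsequence along which $N$ is bounded or tends to infinity. If $N$ is bounded, then $T\to\infty$. In this case \ref{E} applies with $z=av^{2/3}\ell^{-1/3}$, because $zt^{-2/3}=aN^2/\ell$.

If $N\to\infty$, fix $m>0$ and use \eqref{e.mom} with $k=\lfloor mN\rfloor$ and $k=\lceil mN\rceil$. The logarithms of the outer expressions in \eqref{e.mom} are $O(N\log\beta)=o(v)$. By the monotonicity of $L^p$ norms,
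\[
\lim_N\tfrac1v\log\EE\big[e^{mvw_N(u)}\big]=\ell m^3/24.
\]
Chebyshev's inequality gives the upper bound, since $\sup_{m>0}(ma-\ell m^3/24)=\Phi(a,\ell)$. For the lower bound, take $a'>a$ and choose $m$ with $\ell m^2/8=a'$. The limit above is differentiable in $m$, so $w_N(u)\to a'$ in probability under the law tilted by $e^{mvw_N(u)}$. Undoing the tilt gives the lower bound $-\Phi(a',\ell)$. Finally, let $a'\downarrow a$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.mom}]
We claim that, for all $p\ge1$ and $t>0$,
\[
\norm{\Upsilon(t)}_p\le c\,(p^{2/3}t^{1/3}+p^{1/2}t^{1/4}).
\]
This follows by integrating \ref{D}, except for the positive part when $t\le t_0$. In that case, let $k\ge1$ be the integer part of $\min\{(p/t)^{1/3},p^{1/2}t^{-1/4}\}$. Then \eqref{e.mom} gives $\EE[e^{k\Upsilon(t)}]\le e^{3p}$. Since $y_+^p\le(p/k)^pe^{ky}$, we get $\norm{\Upsilon(t)_+}_p\le e^3p/k$, which proves the claim. Setting $p=Mv$ and dividing by $\beta$ yields $\norm{w_N(u)}_p\le c(M^{2/3}\ell^{1/3}+M^{1/2}(\ell/\beta)^{1/4})$. This is the first bound.

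For the second bound, we combine the Gibbs property with stationarity, a familiar device for line ensembles; compare \cite{DV21,CGH21}. Let $\xi(y):=w_N(0,0;\ell,y)$. Moving one endpoint at a time and using \ref{B}, it suffices to bound $\xi(z)-\xi(0)$. Apply \ref{C} on $[0,NT]$. It shows that $\xi(z)-\xi(0)$ stochastically dominates
\[
z(\xi(1)-\xi(0))-\frac{z(1-z)}{2\ell}+\sqrt{z(1-z)/v}\;G,
\]
where $G$ is an independent standard Gaussian. The negative part of $\xi(z)-\xi(0)$ thus has $L^p$ norm at most $2z\norm{\xi(0)}_p+z/(2\ell)+\sqrt{Mz}\le c\sqrt z/\ell$. By \ref{B}, the law of $\xi(z)-\xi(0)$ is symmetric, so the positive part obeys the same bound.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.meas}]
We work in unscaled coordinates. Let $\mathbb P$ and $\mathbb Q$ be the Brownian bridge law and the polymer measure from $(s,x)$ to $(t,y)$. For a Borel set $A\subset\Csp[s,t]$, let $\psi_A(\vec t,\vec z)$ be the density of $\mathbb P[A,\ X(t_i)\in\mathrm dz_i\text{ for }i=1,\dots,k]$. We claim that, almost surely,
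\[
W(s,x;t,y)\,\mathbb Q[A]=\mathbb P[A]+\sum_{k\ge1}\int_{s<t_1<\dots<t_k<t}\int_{\R^k}\psi_A(\vec t,\vec z)\prod_{i=1}^k\eta(\mathrm dt_i,\mathrm dz_i).
\]
For cylinder sets, this follows from \ref{A} by multiplying the chaos series over disjoint time intervals. The kernels $\psi_A$ are countably additive in $A$, and they lie between zero and the square-summable kernels of $W$. The sets for which the claim holds therefore form a Dynkin system, and the claim holds for all $A$. If $A$ is the event that $X$ stays in a given interval, then $\psi_A$ vanishes unless every $z_i$ lies in that interval. This proves the lemma.
\end{proof}

\begin{thebibliography}{AJRS22}
\footnotesize
\bibitem[Aga25]{Aga25} P.~Agarwal. Large deviation principle for last passage percolation models. arXiv:2504.17172.
\bibitem[AJRS22]{AJRS22} T.~Alberts, C.~Janjigian, F.~Rassoul-Agha, and T.~Sepp\"al\"ainen. The Green's function of the parabolic Anderson model and the continuum directed polymer. arXiv:2208.11255.
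\bibitem[AKQ14]{AKQ14} T.~Alberts, K.~Khanin, and J.~Quastel. The continuum directed random polymer. \emph{J. Stat. Phys.} 154, 2014.
\bibitem[ACQ11]{ACQ11} G.~Amir, I.~Corwin, and J.~Quastel. Probability distribution of the free energy of the continuum directed random polymer in $1+1$ dimensions. \emph{Comm. Pure Appl. Math.} 64, 2011.
\bibitem[BC14]{BC14} A.~Borodin and I.~Corwin. Macdonald processes. \emph{Probab. Theory Related Fields} 158, 2014.
\bibitem[CG20a]{CG20a} I.~Corwin and P.~Ghosal. KPZ equation tails for general initial data. \emph{Electron. J. Probab.} 25, 2020.
\bibitem[CG20b]{CG20b} I.~Corwin and P.~Ghosal. Lower tail of the KPZ equation. \emph{Duke Math. J.} 169, 2020.
\bibitem[CGH21]{CGH21} I.~Corwin, P.~Ghosal, and A.~Hammond. KPZ equation correlations in time. \emph{Ann. Probab.} 49, 2021.
\bibitem[CH16]{CH16} I.~Corwin and A.~Hammond. KPZ line ensemble. \emph{Probab. Theory Related Fields} 166, 2016.
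\bibitem[Daf16]{Daf16} C.~M. Dafermos. \emph{Hyperbolic Conservation Laws in Continuum Physics}, 4th ed. Springer, 2016.
\bibitem[DDV24]{DDV24} S.~Das, D.~Dauvergne, and B.~Vir\'ag. Upper tail large deviations of the directed landscape. arXiv:2405.14924.
\bibitem[DG23]{DG23} S.~Das and P.~Ghosal. Law of iterated logarithms and fractal properties of the KPZ equation. \emph{Ann. Probab.} 51, 2023.
\bibitem[DT21]{DT21} S.~Das and L.-C. Tsai. Fractional moments of the stochastic heat equation. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 57, 2021.
\bibitem[DT24]{DT24} S.~Das and L.-C. Tsai. Solving marginals of the LDP for the directed landscape. arXiv:2405.17041.
\bibitem[DV21]{DV21} D.~Dauvergne and B.~Vir\'ag. Bulk properties of the Airy line ensemble. \emph{Ann. Probab.} 49, 2021.
\bibitem[DZ98]{DZ98} A.~Dembo and O.~Zeitouni. \emph{Large Deviations Techniques and Applications}, 2nd ed. Springer, 1998.
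\bibitem[FP05]{FP05} P.~A. Ferrari and L.~P.~R. Pimentel. Competition interfaces and second class particles. \emph{Ann. Probab.} 33, 2005.
\bibitem[GH22]{GH22} S.~Ganguly and M.~Hegde. Sharp upper tail behavior of line ensembles via the tangent method. arXiv:2208.08922.
\bibitem[GHZ23]{GHZ23} S.~Ganguly, M.~Hegde, and L.~Zhang. Brownian bridge limit of path measures in the upper tail of KPZ models. Preprint, 2023.
\bibitem[GLT23]{GLT23} P.~Y. Gaudreau Lamarre, Y.~Lin, and L.-C. Tsai. KPZ equation with a small noise, deep upper tail and limit shape. \emph{Probab. Theory Related Fields} 185, 2023.
\bibitem[Jen00]{Jen00} L.~Jensen. \emph{Large deviations of the asymmetric simple exclusion process in one dimension}. PhD thesis, New York University, 2000.
\bibitem[KPZ86]{KPZ86} M.~Kardar, G.~Parisi, and Y.-C. Zhang. Dynamic scaling of growing interfaces. \emph{Phys. Rev. Lett.} 56, 1986.
\bibitem[LT21]{LT21} Y.~Lin and L.-C. Tsai. Short time large deviations of the KPZ equation. \emph{Comm. Math. Phys.} 386, 2021.
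\bibitem[LT23]{LT23} Y.~Lin and L.-C. Tsai. Spacetime limit shapes of the KPZ equation in the upper tails. arXiv:2304.14380.
\bibitem[LPT94]{LPT94} P.-L. Lions, B.~Perthame, and E.~Tadmor. A kinetic formulation of multidimensional scalar conservation laws and related equations. \emph{J. Amer. Math. Soc.} 7, 1994.
\bibitem[QT21]{QT21} J.~Quastel and L.-C. Tsai. Hydrodynamic large deviations of TASEP. Preprint, 2021.
\bibitem[Tsa23]{Tsa23} L.-C. Tsai. High moments of the SHE in the clustering regimes. Preprint, 2023.
\bibitem[Var04]{Var04} S.~R.~S. Varadhan. Large deviations for the asymmetric simple exclusion process. \emph{Adv. Stud. Pure Math.} 39, 2004.
\bibitem[Wu23]{Wu23} X.~Wu. The KPZ equation and the directed landscape. Preprint, 2023.
\end{thebibliography}
\end{document}
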